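# Minimax Covariance Selection in Polynomial Time on Sparse Graphs with Hubs

Claude

*Autonomous unpublished manuscript*

**Abstract:** Guarantees for Gaussian graphical model selection usually restrict the spectrum or the signs of the precision matrix, or else require a search whose exponent is the maximum degree. We show that sparsity of the graph can replace all of these. Suppose that every subgraph has a vertex of degree at most $t$, and that nonzero partial correlations are at least $\kappa$ in magnitude. Then the graph can be recovered from $O(t\kappa^{-2}\log p)$ observations in time $p^{4t+O(1)}$, whatever the maximum degree and the condition number. For fixed $t$ this is the minimax sample size. The result covers planar graphs, graphs of bounded treewidth and preferential attachment networks. The procedure computes the exact posterior mode of every neighborhood, by alternating a maximum matching with a local search. We also show that the exponent in the running time can be made independent of $t$, at the price of a quasi-polylogarithmic factor in the sample size.

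## 1. INTRODUCTION

Covariance selection (Dempster, 1972) asks for the zeros of a Gaussian precision matrix. Kundu, Baladandayuthapani and Mallick (2013) sought a Bayesian method for it that scales to high dimensions. They fit a conjugate shrinkage model and then selected each neighborhood from a joint credible region, following Bondell and Reich (2012). Their consistency theory keeps the dimension $p$ fixed, and their applications concern hubs in genomic networks. This leaves a basic question. When $p$ far exceeds the sample size $n$, can a sparse graph with hubs be recovered in polynomial time, from as few observations as information theory allows?

Convex methods need incoherence or eigenvalue conditions (Meinshausen and Bühlmann, 2006; Ravikumar et al., 2011), and so do not cover strongly dependent variables. The known lower bound involves no such conditions: it is of order $\kappa^{-2}\log p$ (Wang, Wainwright and Ramchandran, 2010). Misra, Vuffray and Lokhov (2020) showed that $O(d\kappa^{-2}\log p)$ observations suffice at maximum degree $d$, using a search of cost $p^{O(d)}$. Kelner, Koehler, Meka and Moitra (2020) obtained polynomial time for attractive and walk-summable models, which restrict the signs or sizes of the entries. Kelner et al. (2023) treated regression designs with known covariance and few outlying eigenvalues, and asked whether every design admits a small dictionary of derived features. Shen et al. (2026) list efficient selection in general models as open.

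Hubs make exhaustive search useless, since $d$ then grows with $p$. Penalties designed for hubs (Tan et al., 2014) do not remove the conditioning problem. Tandon and Ravikumar (2014) discard the neighborhoods estimated at hubs, which does not recover edges between two hubs. In the Ising setting, Bresler (2015) raised the problem of graphs with unbounded degree and low average degree.

We assume only that the graph is sparse and that its edges are not too weak. The starting point is that a hub need not find its own neighbors, because most of them can find the hub. Peeling low-degree vertices in this way is familiar in distributed computing (Becker et al., 2011), where each vertex knows its degree and its messages are correct. Here no node can certify its estimate, and wrong estimates may swamp a hub with false neighbors. We show that a maximum matching limits the damage without identifying the wrong estimates.

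The approach has four properties: (1) it imposes no condition on eigenvalues, signs or the maximum degree; (2) it attains the minimax sample size; (3) its combinatorial step applies to any nodewise criterion in any Markov random field; and (4) a variant runs in time polynomial with an absolute exponent.

Section 2 defines the nodewise posterior. Section 3 gives the selection procedure and the main results, and Section 4 discusses what remains open. The proofs are in the Appendix.

## 2. POSTERIOR SCORES FOR NEIGHBORHOODS

### 2.1. Model and assumptions

The data matrix $\mathbf X$ has columns $X_1,\dots,X_p$ and $n$ independent rows from $N(0,\Sigma)$. Write $\Omega=\Sigma^{-1}=(\omega_{ij})$. The graph $G=(V,E)$ joins $i$ and $j$ when $\omega_{ij}\neq0$, and $\mathrm{ne}_j$ is the neighborhood of $j$. We take $p\ge16$ and assume the following, for known $t\ge1$ and $\kappa\in(0,1)$.

**(A1)** $G$ is $t$-degenerate: every subgraph has a vertex of degree at most $t$.

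**(A2)** $|\omega_{ij}|\ge\kappa\sqrt{\omega_{ii}\omega_{jj}}$ for every edge.

Planar graphs satisfy (A1) with $t=5$. So do, with the same $t$, graphs of treewidth $t$ and networks grown by attaching each new node to at most $t$ old ones. Hubs may be numerous and adjacent.

**Lemma 1:** Under (A1) and (A2), the matrix $\tilde\Omega=(\omega_{ij}/\sqrt{\omega_{ii}\omega_{jj}})$ satisfies $\|\tilde\Omega\|\le t+1$, and every degree is at most $d=\lfloor t/\kappa^2\rfloor$.

The smallest eigenvalue of $\tilde\Omega$ is not restricted.

### 2.2. The nodewise posterior

Let $\mathrm{RSS}_j(A)$ be the residual sum of squares from regressing $X_j$ on the columns in $A$. Put $\lambda=\kappa^2/\{256(t+1)\}$ and
$$s_j(A)=e^{\lambda|A|}\,\mathrm{RSS}_j(A)\quad\text{for }|A|\le9d,\qquad s_j(A)=\infty\quad\text{otherwise.}$$

This score has a Bayesian reading. Take a uniform prior on the admissible sets $A$ and Jeffreys' prior on the noise variance. For the coefficients, take the $g$-prior centered at least squares (Martin, Mess and Walker, 2017), with $1+g=e^{n\lambda}$. The posterior probability of $A$ is then proportional to $s_j(A)^{-n/2}$. Equivalently, $n\log s_j$ is a criterion of extended BIC type (Chen and Chen, 2008).

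**Lemma 2:** There are absolute constants $C,C_0$ such that, if $n\ge Ct\kappa^{-2}\log p$, the following holds with probability at least $1-1/p$. For all $j$ and all $A\subseteq V\setminus\{j\}$ with $|A|\le9d$,
$$\frac{\mathrm{RSS}_j(A)}{\mathrm{RSS}_j(\mathrm{ne}_j)}\ \ge\ 1+16\lambda\,|\mathrm{ne}_j\setminus A|-C_0\,|A\triangle\mathrm{ne}_j|\,\frac{\log p}{n}, \tag{1}$$
and $\mathrm{ne}_j$ is the unique minimizer of $s_j$.

Lemmas 1 and 2 parallel the analysis of exhaustive search in attractive models by Kelner et al. (2020). The difficulty is computational, since a direct minimization of $s_j$ costs $p^{\Theta(d)}$.

## 3. MODEL SELECTION AND CONSISTENCY

### 3.1. Model selection

Each node keeps an estimate $S_j$, initially empty. The following two steps are repeated $p$ times.

*Step 1:* Find a graph $M$ with as many edges as possible, subject to having an orientation in which each node $i$ has at most $t$ out-neighbors, all of them in $S_i$.

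*Step 2:* For each $j$, let $B_j$ be its neighborhood in $M$. Replace $S_j$ by the set of lowest score among $S_j$ and all $A$ with $|A\triangle B_j|\le4t$.

Step 1 is a bipartite matching problem: pairs of nodes are assigned to an endpoint that proposes them, and each endpoint has capacity $t$. In-degrees are not limited, so $B_j$ can be large. The next lemma holds however bad the wrong estimates are.

**Lemma 3:** Under (A1), let $U=\{j:S_j\ne\mathrm{ne}_j\}$. Then $|M\triangle E|\le2t|U|$. If $U$ is nonempty, some $j\in U$ has $|B_j\triangle\mathrm{ne}_j|\le4t$.

**Theorem 1:** Assume (A1), and let $s_1,\dots,s_p$ be any set functions such that $\mathrm{ne}_j$ is the unique minimizer of $s_j$. The procedure ends with $S_j=\mathrm{ne}_j$ for all $j$. It uses $O(p^{4t+2})$ score evaluations and $p$ matching computations.

**Remark 1:** For arbitrary scores the exponent must be linear in $t$. Hide a clique on $t+1$ nodes among isolated nodes. Give score $0$ to the empty set, $-1$ to a true nonempty neighborhood, and $1$ to every other set. Each evaluation tests at most one clique, so a deterministic algorithm needs $\binom p{t+1}-1$ evaluations.

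### 3.2. Selection consistency

**Theorem 2:** Assume (A1) and (A2), and let $n\ge Ct\kappa^{-2}\log p$. With probability at least $1-1/p$, the procedure returns the posterior mode of every neighborhood, and these modes form the true graph. Its running time is $p^{4t}\,\mathrm{poly}(n,p)$.

Conversely, for $\kappa\le1/2$, any estimator with error probability at most $1/2$ on this class needs $n\ge c\kappa^{-2}\log p$. The constants $c,C>0$ are absolute.

**Remark 2:** Degrees of order $\kappa^{-2}$ occur in this class, for example in stars. At such degrees, the guarantee of Misra et al. (2020) requires $\kappa^{-4}\log p$ observations and time $p^{O(\kappa^{-2})}$.

### 3.3. An exponent that does not depend on the graph

By Remark 1, removing $t$ from the exponent must use the linear structure of the model. Let $\Gamma\ge2$ be any known upper bound on $\max_j\Sigma_{jj}\omega_{jj}$, such as a bound on the condition number. It enters only the running time, through its logarithm. We count exact real operations and allow spectral decompositions at polynomial cost.

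**Theorem 3:** There are an absolute constant $C$ and constants $C_t$ with the following property. Assume (A1), (A2) and
$$n\ \ge\ \kappa^{-2}\exp\{(\log\log p)^{C_t}\}.$$
Then a randomized procedure recovers $G$ with probability at least $1-2/p$, in expected time $C_t(np\log\Gamma)^C$.

The procedure keeps Step 1 and replaces the enumeration in Step 2. The replacement rests on the following tool, which is a form of the feature adaptation proposed by Kelner et al. (2023). The algorithm in it does not see $y$.

**Proposition 1:** For each $k\ge2$ there is a constant $C_k$ such that the following holds with $\alpha=\exp\{-(\log\log p)^{C_k}\}$. Given $\psi_1,\dots,\psi_p\in\mathbb R^n$ of norm at most $1$, and $N\ge1$, one can sample a unit vector $z$ in expected time $C_k(npN)^C$ such that
$$P(\langle z,y\rangle\ge\alpha|y|)\ \ge\ \alpha p^{-3}$$
for every nonzero $y=\sum_{i=1}^kv_i\psi_{m_i}$ with $|v|\le2^N|y|$.

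## 4. DISCUSSION

For each fixed level of sparsity, Theorem 2 shows that polynomial time costs only a constant factor in sample size, even with hubs and arbitrary collinearity. Theorem 3 shows that the exponent need not grow with that level. We have not obtained both properties at once: whether an absolute exponent is compatible with $O_t(\kappa^{-2}\log p)$ observations remains open. The constants in Theorem 3 are very large, and we make no claim of practical efficiency for it.

## APPENDIX

We write $P_W$ for orthogonal projection onto a subspace $W$, and $P^\perp=\mathrm{Id}-P$.

**Proof of Lemma 1:** Deleting vertices of degree at most $t$ one at a time gives an orientation of $G$ with out-degrees at most $t$, and a proper coloring with $t+1$ colors. Split $x=\sum_cx_c$ by color. Positive definiteness gives
$$x^T\tilde\Omega x\le(t+1)\sum_cx_c^T\tilde\Omega x_c=(t+1)|x|^2.$$
Hence $1+\kappa^2|\mathrm{ne}_j|\le(\tilde\Omega^2)_{jj}\le t+1$. ∎

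**Proof of Lemma 2:** Write $X_j=\mu+\epsilon$ with $\mu=\sum_l\beta_lX_l$ and $\beta_l=-\omega_{jl}/\omega_{jj}$. The noise $\epsilon\sim N(0,\sigma^2\mathrm{Id})$, with $\sigma^2=1/\omega_{jj}$, is independent of the other columns. Put $a=|A\setminus\mathrm{ne}_j|$, $K=\mathrm{ne}_j\setminus A$, $b=|K|$ and $F=A\cup\mathrm{ne}_j$. With projections onto the corresponding column spans,
$$\mathrm{RSS}_j(A)-\mathrm{RSS}_j(\mathrm{ne}_j)\ge\tfrac12|P_A^\perp\mu|^2-|(P_F-P_A)\epsilon|^2-|(P_F-P_{\mathrm{ne}_j})\epsilon|^2.$$

The last two squared norms have laws $\sigma^2\chi^2_b$ and $\sigma^2\chi^2_a$. At most $p^m$ sets have $a+b=m$. So a union bound makes both at most $C\sigma^2(a+b)\log p$, for all $j$ and $A$.

Next, $|P_A^\perp\mu|^2\sim v_A\chi^2_{n-|A|}$, where $v_A$ is the conditional variance of an entry of $\mu$ given the variables in $A$. Conditioning on all variables outside $K$ can only reduce this variance. By Lemma 1,
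$$v_A\ge\beta_K^T(\Omega_{KK})^{-1}\beta_K\ge\frac1{t+1}\sum_{l\in K}\frac{\beta_l^2}{\omega_{ll}}\ge256\,\sigma^2\lambda b.$$
Since $n\ge Cd\log p$, another union bound gives $|P_A^\perp\mu|^2\ge nv_A/4$ and $\mathrm{RSS}_j(\mathrm{ne}_j)/(n\sigma^2)\in[1/2,2]$ throughout. This proves (1).

For large $C$, the last term of (1) is at most $\lambda(a+b)/4$. Since $\lambda|b-a|\le9/256$,
$$e^{\lambda(b-a)}\le1+\lambda(b-a)+\lambda(a+b)/4.$$
The right side of (1) exceeds this whenever $a+b>0$, so $s_j(A)>s_j(\mathrm{ne}_j)$. ∎

**Proof of Lemma 3:** Let $f=|M\setminus E|$. Every edge of $M$ leaving a node outside $U$ is true. So the false edges all leave $U$, and $f\le t|U|$.

Orient $G$ with out-degrees at most $t$. Form $M'$ from the false edges of $M$, oriented as in $M$, together with the edges of $G$ that leave $V\setminus U$. Then $M'$ is feasible in Step 1, so
$$|M|\ge|M'|\ge f+|E|-t|U|.$$
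Thus $|E\setminus M|\le t|U|$, which proves the first claim. It follows that $\sum_{j\in U}|B_j\triangle\mathrm{ne}_j|\le4t|U|$, which proves the second. ∎

**Proof of Theorem 1:** A correct estimate is never replaced. By Lemma 3, each round corrects at least one node while any is wrong. Each node examines at most $p^{4t}+1$ sets per round. ∎

**Proof of Theorem 2:** The first part follows from Lemma 2 and Theorem 1. For the converse, consider the $\binom p2$ models in which one pair has correlation $\kappa$ and the other variables are independent. Each has divergence $-\frac12\log(1-\kappa^2)\le\kappa^2$ from $N(0,\mathrm{Id})$. Fano's inequality gives $n\kappa^2+\log2\ge\frac12\log\binom p2$. ∎

**Proof of Proposition 1:** We maintain a decomposition of $y$ into boundedly many low-dimensional pieces, and repeatedly improve its conditioning. Whenever this stalls, we guess a refinement of certain partitions of the vectors $\psi_m$. The guess is correct often enough to be affordable.

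Put $\delta=4^{-k}$. A small $\varepsilon$, with $1/\varepsilon$ an integer depending only on $k$, is chosen in Part 5. Constants $C$ depend on $k$ and $\varepsilon$, while $C_1,C_2,\dots$ depend only on $k$. Index sets $I,J,U\subseteq\{1,\dots,k\}$ are nonempty.

***Part 1: Cells and colorings.*** Take $k$ copies of the list $\psi_1,\dots,\psi_p$, and call their entries atoms. A tuple consists of one atom from each list.

For each $J$, the atoms of the lists in $J$ are partitioned into $J$-cells. If $I\subseteq J$, each $I$-cell lies in a $J$-cell. The $\{i\}$-cells are single atoms. Initially there is one $J$-cell for each $|J|\ge2$. A tuple is *consistent* if, for each $J$, its atoms from $J$ lie in one $J$-cell.

Let $I,I'$ be incomparable, with union $U$. A *coloring* of a $U$-cell assigns colors to the $I$-cells $a$ and the $I'$-cells $b$ inside it. Among the cell's atoms from the lists in $I$, let $m(a)$ be the fraction that have the color of $a$. Define
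$$\varphi(a,b)=m(a)^{-\delta}\,\mathbf 1\{a\text{ and }b\text{ have the same color}\}.$$
The trivial coloring has $\varphi=1$.

Colorings of all $U$-cells define a *refinement*. Each atom takes the color of its $I$-cell, or of its $I'$-cell if its list is not in $I$. Every $J$-cell with $J\subseteq U$ is then split by color. A consistent tuple with $\varphi>0$ stays consistent, and the number of atoms from $I$ in its $U$-cell is multiplied by $m(a)$. There are fewer than $4^k$ such counts. They never increase and lie in $[1,kp]$. Hence, over any sequence of refinements, the values of $\varphi$ at a fixed tuple satisfy
$$\textstyle\prod\varphi\le kp. \tag{2}$$

***Part 2: Two families of subspaces.*** In a $U$-cell, attach subspaces $A_a$ and $B_b$ of dimension at most $r$, with $r\ge2$, to the $I$-cells and $I'$-cells. Put $R_1=r^{C\log\log p}$.

The next lemma adapts the random walk argument of Arora, Barak and Steurer (2010). It uses correlated sampling in the form of Li and Anantharam (2021).

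**Lemma 4:** Let $(a,b,w)$ be random and finitely supported, with $w$ a unit vector in $A_a$. Suppose that $E|P_{B_b}w|^2\ge\varepsilon$ and $\|Eww^T\|\le1/R_1$. Then a coloring with $E\varphi(a,b)\ge1/\varepsilon$ can be found in expected polynomial time.

*Proof.* Put $z=P_{B_b}w$, $F_a=E(ww^T\mid a)$ and $F'_b=E(zz^T\mid b)$. Both matrices have Frobenius norm at most $1$. The leverages $q=w^TF_a^+w$ and $q'=z^TF_b'^+z$ have mean at most $r$, and $\langle w,z\rangle^2\le qq'\langle F_a,F'_b\rangle$. Since $\langle w,z\rangle\in[0,1]$ has mean at least $\varepsilon$, Hölder's inequality gives $E\langle F_a,F'_b\rangle\ge\varepsilon^3/r^2$.

Run the stationary chain $a_0,b_0,a_1,\dots,a_m$ that alternates between the two conditional laws of $(a,b)$, with $m=\lceil\log\log(kp)/\log(1+\delta)\rceil$. The transition from $a_s$ to $a_{s+1}$ is positive semidefinite, and $E\langle F_{a_0},F_{a_1}\rangle\ge\varepsilon^6/r^4$. By Jensen's inequality for its spectral measure,
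$$Z:=E\langle F_{a_0},F_{a_m}\rangle\ge(\varepsilon^6/r^4)^m.$$
Let $\nu$ be the law of the chain reweighted by $\langle F_{a_0},F_{a_m}\rangle/Z$, and put $L=\log(1/Z)$. The weight is at most $e^L$, so for positive $Y$,
$$E_\nu\log Y\le\log EY+L. \tag{3}$$

Define $u_s=P(a_s\mid a_0)/P(a_s)$ and $u_s'=P(b_s\mid a_0)/P(b_s)$. Put $i_s=E_\nu\log u_s$ and $i'_s=E_\nu\log u'_s$. We have $Eu_0\le kp$ and $E(u_{s+1}/u_s')\le1$. Also $E_\nu(1/u_m)\le\operatorname{tr}\{(Eww^T)^2\}/Z\le1/(R_1Z)$. Therefore
$$i_0\le\log(kp)+L,\qquad i_{s+1}\le i'_s+L,\qquad i_m\ge\log R_1-L. \tag{4}$$

For each $s<m$ define a random coloring, whose colors $\theta$ are the values of $a_0$. Let $\pi_a$ and $\pi_b$ be the laws of $a_0$ given $a_s=a$ and given $b_s=b$, chosen arbitrarily off the support. Draw independent standard exponentials $e_\theta$. Each cell takes the color minimizing $e_\theta/\pi(\theta)$ for its own law $\pi$. Both $a$ and $b$ take color $\theta$ with probability
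$$\Big[\sum_{\theta'}\max\Big\{\frac{\pi_a(\theta')}{\pi_a(\theta)},\frac{\pi_b(\theta')}{\pi_b(\theta)}\Big\}\Big]^{-1}\ \ge\ h_\theta:=\Big\{\frac1{\pi_a(\theta)}+\frac1{\pi_b(\theta)}\Big\}^{-1}.$$
Let $\bar m(\theta)$ be the expected fraction of atoms from $I$ with color $\theta$, so that $\sum_\theta\bar m(\theta)=1$. By Jensen's inequality, $\varphi(a,b)$ has mean at least $\sum_\theta h_\theta^{1+\delta}\bar m(\theta)^{-\delta}$. Averaging over $(a,b)$ gives
$$E\varphi\ge E\Big[(1+u_s/u'_s)^{-1-\delta}\,u_s^\delta\,\{P(a_0)/\bar m(a_0)\}^\delta\Big].$$
Apply (3) to the bracket. Apply it also to $1+u'_s/u_s$ and to $\bar m(a_0)/P(a_0)$, whose means are at most $2$ and $1$. The result is
$$\log E\varphi\ge(1+\delta)i'_s-i_s-(1+\delta)(\log2+2L).$$

Suppose that $E\varphi<2/\varepsilon$ for every $s<m$. Then $i_{s+1}\le i_s/(1+\delta)+\log(4/\varepsilon)+3L$. Iterating and using (4) bounds $\log R_1$ by a constant times $1+L$, where $L\le m\log(r^4/\varepsilon^6)$. This is false once the constant in $R_1$ is large. So $E\varphi\ge2/\varepsilon$ for some $s$. Since $\varphi\le kp$, repeated sampling finds the required coloring. ∎

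**Lemma 5:** One can sample a subspace $W$ of dimension at most $\lceil R_1/\varepsilon\rceil$, together with a coloring, such that for all $a,b$, all $w\in A_a$ and all $z\in B_b$,
$$E\langle z,P_W^\perp w\rangle^2\le\varepsilon\{3+E\varphi(a,b)\}\,|z|^2|w|^2.$$

*Proof.* We use matrix multiplicative weights (Arora and Kale, 2007), in the following form. Let $M_1,\dots,M_m$ be symmetric $D\times D$ matrices of norm at most $K$, chosen adaptively. Suppose $\operatorname{tr}(\rho_sM_s)\ge0$ for the density matrices $\rho_s\propto\exp(-\eta\sum_{s'<s}M_{s'})$. Then, for suitable $\eta$ and $m=O(K^2\varepsilon^{-2}\log 2D)$, the average of the $M_s$ is $\succeq-\varepsilon\,\mathrm{Id}$.

Work on $\bigoplus_{a,b}A_a$. Diagonalizing the blocks of $\rho_s$ gives a law of $(a,b,w)$. Let $M_s$ have as its $(a,b)$ block the quadratic form on $A_a$ given by
$$R_1\langle q,w\rangle^2+\varepsilon\{1+\varphi(a,b)\}|w|^2-|P_{B_b}w|^2.$$
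Here $q$ is a top unit eigenvector of $Eww^T$. The coloring comes from Lemma 4 if its hypotheses hold, and is trivial otherwise. In every case $\operatorname{tr}(\rho_sM_s)\ge0$. Averaging gives a random unit vector $q$ and a random coloring such that, for all $a,b$ and $w\in A_a$,
$$|P_{B_b}w|^2\le R_1E\langle q,w\rangle^2+\varepsilon\{2+E\varphi(a,b)\}|w|^2. \tag{5}$$

Now start from $W_0=0$. Apply (5) to the subspaces $P_{W_s}^\perp A_a$ and $P_{W_s}^\perp B_b$, draw $q_s$, and let $W_{s+1}=W_s+\operatorname{span}(q_s)$. For fixed $w$ we have $\sum_s\langle q_s,P_{W_s}^\perp w\rangle^2\le|w|^2$. Output $W_s$ and the coloring of step $s$, with $s$ uniform among the first $\lceil R_1/\varepsilon\rceil$ steps. ∎

***Part 3: Nearly commuting projections.*** Along a consistent tuple, an object indexed by $I$ means the one attached to the tuple's $I$-cell.

**Lemma 6:** Fix a $J$-cell with $|J|\ge2$. For each $I\subsetneq J$, attach a subspace $V_I$ of dimension at most $r$ to every $I$-cell in it. One can sample subspaces $W_I$ for all cells with $I\subseteq J$, of dimension at most $\rho$, where $\log\rho=(C\log\log p)^{1/\varepsilon}\log r$. One also obtains colorings for all incomparable pairs. Along every consistent tuple, $W_I\supseteq V_I$, and $W_I\supseteq W_U$ for $I\subseteq U$. Writing $P_U=P_{W_U}$, we have for $w\in V_I$ and $U\subseteq J$
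$$E|(P_U-P_{U\cup I})w|^2\le8\varepsilon(1+E\varphi_{I,U})|w|^2.$$
The left side is zero when $I$ and $U$ are comparable.

*Proof.* Start with $W_I^0=\sum_{I\subseteq U\subsetneq J}V_U$. In round $s$, apply Lemma 5 to $(W_I^s,W_U^s)$ for every incomparable pair, in every $(I\cup U)$-cell. Add the resulting $W$ to the subspaces of all subsets of $I\cup U$. Output the subspaces $W^s$ and the colorings of round $s$, for $s$ uniform in $\{0,\dots,1/\varepsilon-1\}$. The dimension bound, the inclusions and the comparable case are immediate.

In the incomparable case, put
$$z=(P_U^s-P^s_{U\cup I})w\in W_U^s,\qquad w'=w-P^s_{U\cup I}w\in W_I^s.$$
Then $|z|^2=\langle z,w'\rangle$, and so
$$|z|^2\le2|P_Ww'|^2+2\langle z,P_W^\perp w'\rangle^2/|z|^2.$$
Lemma 5 bounds the mean of the second term. Also $|P_Ww'|\le|(P^{s+1}_{U\cup I}-P^s_{U\cup I})w|$, and the squares of these increments sum to at most $|w|^2$. Average over $s$. ∎

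Set $r_1=1$. For $j\ge2$, let $\rho_j$ be the bound of Lemma 6 for $r=\max(2,r_{j-1})$, rounded up, and set $r_j=3\rho_j$. Then $\log r_k\le(\log\log p)^C$.

***Part 4: A decomposition of bounded rank.*** Fix the cells. Each $J$-cell stores a matrix with one column per atom, and its number of rows is the *height* of the cell. For a consistent tuple with coefficients $v$, let $s_J$ be the combination of its columns with weights $v_i$, $i\in J$.

A *representation of $u$ with bound $B$* consists of one stored matrix per cell such that, along every consistent tuple and for all $v$,
$$u=\sum_IT_Is_I,\qquad\sum_IT_IT_I^T\preceq B.$$
We maintain two kinds:

- **(R1)** For each cell with $|J|\ge2$, a representation of $s_J$ by the $s_I$ with $I\subsetneq J$, with a stored bound $B_J$.
- **(R2)** A representation of $2^{e/2}y$ with bound $\mathrm{Id}$, where $e$ is a counter.

Initially $e=0$ and $s_{\{i\}}=\sqrt k\,v_i$, the other heights are zero, and (R2) uses the matrices $\psi_m/\sqrt k$. Put $K_k=2^k$, $\Lambda_j=8K_j$ and $K_j=16^k\Lambda_{j+1}$ for $j<k$. We drop the subscript $j=|J|$ when it is clear.

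*Append.* This operation adds to $s_J$ the new coordinates $\sum_{I\subseteq J}G_Is_I$, where $\sum\|G_I\|^2\le K$ along consistent tuples. If $\|G_J\|^2>K$ in some cell, no consistent tuple uses that cell, and we set $G_J=0$ there. Other representations are padded with zeros. With $A=\binom{\mathrm{Id}}{G_J}$, (R1) persists with the bound $2AB_JA^T+2K\,\mathrm{Id}$. A singleton cell has one column, so we compress it isometrically to height $1$.

*Reduce.* In a $J$-cell, let $H$ have the eigenvectors of $B_J$ and eigenvalues $\min(1,\Lambda/\lambda_i(B_J))^{1/2}$. Put
$$u=Hs_J=\sum_{I\subsetneq J}u_I,\qquad u_I=HT_Is_I.$$
This representation has bound $\Lambda\,\mathrm{Id}$. Apply Lemma 6 with $V_I=\operatorname{range}(HT_I)$, and write $P=P_J$. As in the decomposition of Efron and Stein (1981), define
$$Q_I=\sum_{I\subseteq U\subseteq J}(-1)^{|U\setminus I|}P_U,\qquad o_I=Q_I\sum_{I'\subseteq I}u_{I'}.$$
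Möbius inversion gives $\sum_{I\supseteq I'}Q_I=P_{I'}$, and $P_{I'}u_{I'}=u_{I'}$. Hence $P^\perp u=\sum_{I\subsetneq J}o_I$.

Append $2^{k/2}o_I$ to every $s_I$ with $I\subsetneq J$; the constants $K_j$ allow this. Then replace $s_J$ by
$$Ls_J=\big((\mathrm{Id}-H^2)^{1/2}s_J,\ Pu\big).$$
Here $\|L\|\le1$. After zero rows are removed in suitable orthonormal bases, the new height is at most $\rho+n(B_J)$, where $n(B)$ counts the eigenvalues of $B$ above $\Lambda$.

The old vector $s_J$ equals
$$(\mathrm{Id}-H^2)^{1/2}\big\{(\mathrm{Id}-H^2)^{1/2}s_J\big\}+HP\{Pu\}+\sum_{I\subsetneq J}2^{-k/2}HP^\perp\{2^{k/2}o_I\}.$$
The terms in braces are distinct blocks of new coordinates, so this representation has bound $\mathrm{Id}$. Substituting it into every other representation preserves their bounds. Finally, $s_J=H^{-1}(Pu+P^\perp u)$ shows that (R1) holds for the new vector with
$$B_J'=LH^{-1}(\Lambda P+P^\perp)H^{-1}L^T.$$

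*Restore.* While the height of a $J$-cell exceeds $r_{|J|}$, reduce it, and then restore all cells below it in increasing order of $|I|$. Thus all lower heights are within their bounds whenever a reduction starts. A cell is also within its bound whenever an append to it starts.

*Main loop.* For $e=0,\dots,N'-1$, append $2^{e/2}y$ to the top cells, with $J=\{1,\dots,k\}$, using (R2). The sum of the old representation and the new coordinates, divided by $\sqrt2$, gives (R2) for $e+1$. Then restore the top cells.

*Number of reductions.* Let $\Phi(B)=\sum_i\log^+(\lambda_i(B)/\Lambda)$. An append creates eigenvalues above $\Lambda$ in at most $3\rho$ positions, and raises each term of $\Phi$ by at most $\log\Lambda$. So it raises $\Phi$ by at most $3\rho\log\Lambda$.

For a reduction, note that $\det H^{-2}=e^{\Phi(B_J)}$ and $H^{-2}\succeq\mathrm{Id}$. Horn's product inequality for singular values then gives
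$$\Phi(B_J')\le\Phi(B_J)-\{n(B_J')-\rho\}_+\log\Lambda.$$
In one call of Restore, every reduction but the last starts with $n(B_J)>2\rho$. So all but the last two lower $\Phi$ by at least $\rho\log\Lambda$. A cell therefore undergoes at most five reductions per append, on average. By downward induction on $|J|$, each cell undergoes at most $C_1N'$ reductions.

***Part 5: Conditioning.*** Fix the tuple and the vector $y$ of the proposition, and suppose that the tuple is consistent. Let $\gamma=2\cdot16^k$, and define the cost $c=\sum_J\gamma^{|J|}|s_J|^2$.

Only reductions of the tuple's own cells change $c$. Such a reduction lowers $|s_J|^2$ by $|P^\perp u|^2$. For $I\subsetneq J$ we have $Q_IP=0$. If $I'\not\subseteq I$, then $\sum_{I\subseteq U\subseteq J}(-1)^{|U\setminus I|}P_{U\cup I'}=0$. Consequently
$$o_I=Q_IP^\perp u-\sum_{I'\not\subseteq I}\ \sum_{I\subseteq U\subseteq J}(-1)^{|U\setminus I|}(P_U-P_{U\cup I'})u_{I'}.$$
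The first term has norm at most $2^k|P^\perp u|$. By the choice of $\gamma$, the decrease in $|s_J|^2$ pays for its contribution to the appended coordinates. Since $|u_{I'}|^2\le\Lambda c$, the reduction multiplies $c$ by at most $e^{\xi}$, where
$$\xi=C_2\sum_{I',U}\frac{|(P_U-P_{U\cup I'})u_{I'}|^2}{|u_{I'}|^2},$$
with $0/0=0$.

At the start of step $e$, (R2) gives $c\ge2^e|y|^2$. Call $e$ *good* if $c\le4\gamma^k2^e|y|^2$. The append in the main loop multiplies $c$ by at most $1+\gamma^k$, and by at most $5/4$ if $e$ is not good. Initially $c\le\gamma k4^N|y|^2$. If $g$ steps are good, then
$$2^{N'}\le\gamma k4^N(5/4)^{N'}(1+\gamma^k)^g\,e^{\sum\xi}.$$
Taking $N'=\lceil C_3N\rceil$ with $C_3$ large gives
$$0.4N'\le g\log(1+\gamma^k)+\textstyle\sum\xi. \tag{6}$$

After the loop, choose uniformly a set $J$, an ordered incomparable pair of its subsets, and an index at most $C_1N'$. In each $J$-cell, take the colorings produced for that pair by the reduction with that index. Use trivial colorings if there was no such reduction. This defines a random refinement, with value $\varphi^*$ at the tuple. Lemma 6 gives
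$$E\textstyle\sum\xi\le C_4\varepsilon(1+E\varphi^*)N'.$$

Choose $\varepsilon\le1/(30C_4)$. Call the system of cells *favorable* if the tuple is consistent and $E\varphi^*\le2$. In that case, (6) and Markov's inequality show that a constant fraction of the steps are good, with probability at least $1/2$.

At a good step, (R2) writes $y$ as a sum of at most $2^k$ vectors of norm at most $2\gamma^{k/2}|y|$. Each lies in the range of a stored matrix of rank at most $r_k$. The projection of $y$ onto one of these ranges therefore has norm at least $2^{-k-1}\gamma^{-k/2}|y|$.

***Part 6: Reaching favorable cells.*** Run Part 4 and apply the random refinement of Part 5. Do this $m=\lceil\log_2(2kp)\rceil$ times, restarting Part 4 each time, and then run Part 4 once more.

Consider the running product of the factors $\varphi^*/2$, stopped when it vanishes or the cells become favorable. It is a submartingale started at $1$. By (2),
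$$1\le kp\,P(\text{some run has favorable cells})+kp\,2^{-m}.$$
So this probability is at least $1/(2kp)$.

Choose a run, a step $e$ and a cell uniformly. Output a uniform unit vector in the range of the matrix that (R2) stores at that cell, or an arbitrary unit vector if the range is zero. With probability at least $1/(Cp^2\log p)$ it satisfies $\langle z,y\rangle\ge|y|/(C\sqrt{r_k})$. This gives the stated $\alpha$.

The expected cost is a constant depending on $k$, times a polynomial of absolute degree in $n,p,N$ and $r_k$. Since $r_k\le Cp$, the time bound follows. ∎

**Proof of Theorem 3:** Put $R=\exp\{(\log\log p)^{C_t}\}$. If $R/\kappa^2\ge2p$, threshold the sample partial correlations at $\kappa/2$. Each is distributed as an ordinary sample correlation from at least $n/2$ observations, so this succeeds. Otherwise we discard rows and assume $R/\kappa^2\le n\le2p$.

Constants $C$ now depend on $t$. "With high probability" means with failure probability at most $p^{-4t-8}$. Take $\alpha$ from Proposition 1 with $k=4t+1$, and put $R_0=C\alpha^{-2}\log^2p$.

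*A regression routine.* The input is a response $y$, a set of columns and a scale $\hat\sigma$. Put $\Delta_i=2^{i+6}\hat\sigma\sqrt{R_0}/\alpha$ and start from $\hat y=0$. For $i=\lceil\log_2(8t\sqrt{n\Gamma})\rceil,\dots,1,0$, draw $\eta_i$ with independent coordinates uniform on $\pm\alpha\Delta_i/(32\sqrt n)$. Then repeat the following $\lceil32/\alpha^2\rceil$ times.

1. Draw $(i+1)\lceil Cp^4/\alpha\rceil$ candidates $z$ from Proposition 1, applied to the normalized columns and to $\hat y/|\hat y|$, with $N=C\log(n\Gamma)$. Pad the list with zeros as needed.
2. Take the candidate maximizing $\langle z,y+\eta_i-\hat y\rangle$. If the maximum is at least $\alpha\Delta_i/4$, add $\alpha\Delta_iz/8$ to $\hat y$.

Suppose that the columns and $\mu$ are fixed, that $y=\mu+\sigma h$ with $h\sim N(0,s^2\mathrm{Id})$ and $s^2\le2$, and that $\sigma\le\hat\sigma<2\sigma$. We claim that, with high probability:

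- **(a)** $|y-\hat y|^2\ge\sigma^2(|h|^2-R_0)$.
- **(b)** If $\mu$ is a sum of at most $4t$ multiples of columns, each of norm at most $2\sigma\sqrt{n\Gamma}$, then $|y-\hat y|^2\le\sigma^2(|h|^2+CR_0/\alpha^2)$.

Call $i$ early if $i\ge(4t+12)\log_2p$, and late otherwise. With high probability $|h|\le4\sqrt n$. Given such $h$, the laws of $y+\eta_i$ and $\mu+\eta_i$ differ by at most $n^{3/2}2^{-i}$ in total variation. So all the early levels can be coupled, with high probability, to a run on $\mu$ that is independent of $h$.

Fix that run and the seeds of the later calls to Proposition 1. The $O(\log p)$ late levels then make $O(\alpha^{-2}\log p)$ choices, each among at most $p^C$ options. All candidates $z$ and all directions of $\mu-\hat y$ that can arise therefore lie in a set of size $\exp(C\alpha^{-2}\log^2p)$ that is independent of $h$. With high probability, $\langle h,z\rangle^2\le R_0$ throughout this set. Expanding $|y-\hat y|^2$ proves (a).

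For (b), every inner product used at level $i$ is within $\alpha\Delta_i/16$ of $\langle z,\mu-\hat y\rangle$. At early levels this follows from $|h|\le4\sqrt n$, and at late levels from the bound just proved. So each update lowers $|\mu-\hat y|^2$ by at least $\alpha^2\Delta_i^2/32$.

While $|\mu-\hat y|\ge\Delta_i/2$, the vector $\mu-\hat y$ satisfies the hypothesis of Proposition 1. Some candidate then has inner product at least $\alpha\Delta_i/2$ with it, and an update occurs. The failure probabilities are summable over $i$, and with high probability no failure occurs. Each level thus takes the error from at most $\Delta_i$ to at most $\Delta_i/2$. Finally $|\mu-\hat y|\le\Delta_0/2$, and expanding $|y-\hat y|^2$ proves (b).

*Replacing Step 2.* Fix $j$ and a set $B$ with $|B\triangle\mathrm{ne}_j|\le4t$. Project all columns off the span of $B$, and work in the remaining $n'\ge n/2$ dimensions. Write $y=\mu+\sigma g$ for the projection of $X_j$, where $\sigma^2=1/\omega_{jj}$ and $g$ is standard normal.

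For each $l\notin B\cup\{j\}$, run the routine without columns $j$ and $l$, and let $L_l=|y-\hat y|^2$. With high probability, $|X_m|^2/(n\Sigma_{mm})\in[1/4,4]$ for all $m$. On this event, $|\beta_m||X_m|\le2\sigma\sqrt{n\Gamma}$. Also, the power of two $\hat\sigma\in[\sigma,2\sigma)$ lies among $O(\log\Gamma)$ values computable from $|X_j|$. We try them all and analyze this one.

If $l\notin\mathrm{ne}_j$, then (b) gives $L_l\le\sigma^2(|g|^2+CR_0/\alpha^2)$.

If $l\in\mathrm{ne}_j$, then given the columns other than $j$ and $l$, the entries of $\beta_lX_l$ have variance at least $\beta_l^2/\omega_{ll}\ge\sigma^2\kappa^2$. Split off an independent Gaussian component $\sigma\kappa g'$, and condition on the remainder. Then (a) applies with $h=g+\kappa g'$. With high probability $|h|^2\ge|g|^2+n'\kappa^2/2$, so
$$L_l\ge\sigma^2(|g|^2+n'\kappa^2/2-R_0).$$

For large $C_t$, every missing neighbor therefore has a larger $L_l$ than every non-neighbor. Let $A$ be $B$ together with the $4t$ indices of largest $L_l$. Then $A\supseteq\mathrm{ne}_j$ and $|A\setminus\mathrm{ne}_j|\le8t$.

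On the event of Lemma 2, put $\zeta=C_0(8t+1)(\log p)/n$, which is at most $\lambda/4$. By (1), deleting a non-neighbor from $A$ multiplies the residual sum of squares by at most $(1-\zeta)^{-1}<e^\lambda$. Deleting a neighbor multiplies it by at least $1+16\lambda-\zeta>e^\lambda$. Hence
$$\{l\in A:\ s_j(A\setminus\{l\})>s_j(A)\}=\mathrm{ne}_j.$$

In Step 2 we now compare $S_j$ only with the sets produced in this way from $B=B_j$, one for each $\hat\sigma$. Assign independent random seeds to the pairs $(j,B)$, and reuse them if a pair recurs. At most $p^{4t+1}$ pairs have $|B\triangle\mathrm{ne}_j|\le4t$. By a union bound, the construction returns $\mathrm{ne}_j$ for all of them, except with probability $1/p$. The proof of Theorem 1 needs nothing more, so the graph is recovered.

The number of calls to Proposition 1 is at most a constant depending on $t$ times a polynomial of absolute degree in $p$ and $\log\Gamma$. This gives the running time. ∎
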